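\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{introthm}{Main Theorem}
\newtheorem{introcor}{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\g}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fn}{\mathfrak n}
\newcommand{\cC}{\mathcal C}
\newcommand{\cR}{\mathcal R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cY}{\mathcal Y}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\AL}{\mathbb L}
\newcommand{\one}{\mathbf 1}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\cd}{\mathrm{cd}}
\newcommand{\wt}{\mathrm{wt}\,}
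\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\bt}{\boxtimes}

\title{Rigid tensor categories for $W$-algebras\\ at all non-critical levels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the $C_1$-cofinite modules of the simple $W$-algebra $W_k(\g,f)$ have finite length and form a rigid braided tensor category, for every simple Lie algebra $\g$, every nilpotent element $f$ and every non-critical level $k$. The category is ribbon if $f$ is even. For $f=0$ and $k$ admissible this is the rigidity of ordinary modules of affine vertex operator algebras. The method also applies to simple affine vertex superalgebras.

The key step is that the contragredient of a simple ordinary module of a $W$-algebra is a twist of that module by an automorphism.
\end{abstract}

\section{Introduction}

Modules of a vertex operator algebra are expected to form braided tensor categories with duals. Beyond the rational case, the first large family for which this was established is the category $\cO_\ell(\g)$ of ordinary modules of the simple affine vertex operator algebra $\AL_\ell(\g)$ at an admissible level $\ell$ and its relatives. Creutzig, Huang and Yang constructed its tensor structure \cite{CHY}, and Creutzig proved that it is ribbon for simply-laced $\g$ \cite{C}. The category is semisimple \cite{Ar3}, so the rigidity theorem of Etingof and Penneys \cite{EP} now covers all types. Liu and Wang identify it with a quantum group category \cite{LW}. Recently McRae removed semisimplicity from the theorem of Etingof and Penneys, and deduced rigidity for simple self-dual $C_2$-cofinite vertex operator algebras \cite{M2}.

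The affine vertex operator algebra is the member $f=0$ of the family of $W$-algebras. Let $W^k(\g,f)$ be the universal $W$-algebra with its Dynkin conformal vector, and let $W_k(\g,f)$ be its simple quotient. The analogue of $\cO_\ell(\g)$ for a vertex operator algebra $V$ is the category $\cC(V)$ of $C_1$-cofinite modules. For $W$-algebras, rigidity is known in the exceptional cases, which are rational \cite{M1}, and for certain categories at irrational level \cite{CDN,AFO}. The general rigidity theorems do not apply directly. They need a category that is closed under contragredients, while $\cC(V)$ is not even known to be abelian for general $V$. We settle this for all $W$-algebras.

\begin{introthm}\label{main1}
Let $\g$ be a simple Lie algebra, $f\in\g$ a nilpotent element and $k\neq -h^\vee$ a complex number. Then $\cC(W_k(\g,f))$ is closed under submodules and contragredients, and all its objects have finite length. It is a rigid braided tensor category in which the dual of a module is its contragredient. If $f$ is even, it is a ribbon category.
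\end{introthm}

This is Theorem \ref{thm:W}. We do not include semisimplicity or finiteness in the word ribbon, since both already fail for the Virasoro algebra at central charge one. If $f$ is not even, then $W^k(\g,f)$ has fields of half-integer weight and $e^{2\pi iL_0}$ is not a module map, which is why we claim no twist in that case. For $f=0$ and admissible $\ell$ we have $\cC(\AL_\ell(\g))=\cO_\ell(\g)$, so we recover Main Theorem 1 of \cite{C}. Passing to the simple quotient is necessary: no other quotient of $W^k(\g,f)$ has the stated property, see Proposition \ref{prop:sharp}.

The proof has two independent parts, which we now describe.

\subsection{Contragredient modules of $W$-algebras}

For an automorphism $\varphi$ of $V$ and a module $M$, let $M^\varphi$ be the module with vertex operator $Y(\varphi(a),z)$. Complete $f$ to an $\mathfrak{sl}_2$-triple $(e,h,f)$. Every automorphism of $\g$ that fixes the triple acts on $W^k(\g,f)$.

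\begin{introthm}\label{main2}
Let $k\neq-h^\vee$ and let $S$ be a simple ordinary $W^k(\g,f)$-module. Then $S'\cong S^\varphi$ for some automorphism $\varphi$ of $\g$ that fixes $(e,h,f)$.
\end{introthm}

This is Theorem \ref{thm:dual}. It is familiar for $f=0$, and for principal $f$ it follows from \cite{Ar1}. For general $f$ the simple modules are not described by highest weights. We use instead the theorems of Duflo \cite{D} and Losev \cite{Lo1,Lo2} on primitive ideals. The point is that twisting preserves $C_1$-cofiniteness, so we never need to know which simple modules are $C_1$-cofinite.

\subsection{A criterion for rigidity}

The second part passes from simple modules to all modules.

\begin{introthm}\label{main3}
Let $V$ be a simple, self-dual, strongly finitely generated vertex operator superalgebra of CFT type, which is purely even or has integer weights. Suppose that the contragredient of every simple $C_1$-cofinite module is $C_1$-cofinite. Then $\cC(V)$ is closed under submodules and contragredients, its objects have finite length, and it is a rigid braided tensor category.
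\end{introthm}

This is Theorem \ref{thm:criterion}. Its proof rests on Huang's monoidal structure on $C_1$-cofinite modules \cite{H} and on the idea of Etingof and Penneys \cite{EP} to compare $n!$ permutation braids with a space of exponential dimension. The rigidity step, Theorem \ref{thm:rigid}, is a form of McRae's theorem \cite{M2} and we claim no novelty for it. We need the braid argument for degenerate pairings as well, and before $\cC(V)$ is known to be abelian, so we give all proofs.

\begin{introcor}\label{introcor}
Let $\g$ be a finite-dimensional simple Lie superalgebra with a non-degenerate even invariant supersymmetric form, and let $k\neq-h^\vee$. Then the finitely generated grading-restricted modules of $\AL_k(\g)$ have finite length and form a ribbon category.
\end{introcor}

See Corollary \ref{cor:super}. Boundary admissible levels are treated in \cite{LiW}, and $\mathfrak{osp}_{1|2n}$ at irrational level in \cite{CMY}. We do not know whether the hypothesis on simple modules in Main Theorem \ref{main3} holds for every $V$.

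\section{$C_1$-cofinite modules}

\subsection{Definitions}

Throughout, $V=\bigoplus_{n\in\frac12\ZZ_{\geq0}}V_n$ is a vertex operator superalgebra with $V_0=\CC\one$, which is purely even or has integer weights. We write $V_+=\bigoplus_{n>0}V_n$ and $Y(a,z)=\sum a_{(n)}z^{-n-1}$. A module is a direct sum of finite-dimensional generalized $L_0$-eigenspaces whose eigenvalues have real parts bounded below. Simple modules are ordinary, that is, $L_0$ acts semisimply on them. Morphisms and intertwining operators are even, and the latter may be logarithmic. If $V$ is purely even, then so are its modules. The contragredient of $M$ is $M'$, and $V$ is self-dual if $V\cong V'$.

For a module $M$ put
\[
C_1(M)=\mathrm{span}\{a_{(-1)}m\mid a\in V_+,\ m\in M\},\qquad \overline M=M/C_1(M),\qquad \cd(M)=\dim\overline M.
\]
Then $\cC(V)$ is the category of modules with $\cd(M)<\infty$. Let $\cR(V)$ be the subcategory of those $M$ for which also $M'\in\cC(V)$.

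Since $a_{(-n)}$ is a multiple of $(L_{-1}^{n-1}a)_{(-1)}$, we have $a_{(-n)}M\subset C_1(M)$ for $a\in V_+$ and $n\geq1$. If $E$ is a graded complement of $C_1(M)$, then induction on the weight shows that $M$ is spanned by the spaces $a^1_{(-1)}\cdots a^r_{(-1)}E$ with $a^i\in V_+$. Hence a non-zero object of $\cC(V)$ is finitely generated and has a simple quotient. Its weights lie in finitely many cosets of $\ZZ$. The functor $M\mapsto\overline M$ is right exact. So $\cC(V)$ is closed under quotients and extensions, and $\cR(V)$ is closed under extensions.

\begin{lem}\label{lem:nil}
An endomorphism $\phi$ of $M$ that induces zero on $\overline M$ is nilpotent on each weight space.
\end{lem}
\begin{proof}
The image of $\phi^r$ lies in the span of the spaces $a^1_{(-1)}\cdots a^r_{(-1)}M$ with $a^i\in V_+$. The real parts of the weights occurring there tend to infinity with $r$.
\end{proof}

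\subsection{Tensor products}

We use the following existence results.

\begin{thm}\label{thm:tensor}
The category $\cC(V)$ carries the braided monoidal structure of Huang, Lepowsky and Zhang \textup{\cite{HLZ}} in each of the following cases.
\begin{enumerate}
\item $V$ is purely even and has integer weights \textup{\cite{H}}.
\item $\cC(V)$ is closed under contragredients \textup{\cite{CJORY}}; see \textup{\cite[Section 2]{CMOY}} and \textup{\cite[Section 3]{CKM}} for $\frac12\ZZ$-graded superalgebras.
\end{enumerate}
\end{thm}

We need these properties of the structure. There is an intertwining operator $\cY$ of type $\binom{M\bt N}{M\ N}$ whose coefficients span $M\bt N$. Composition with it identifies $\Hom(M\bt N,P)$ with the intertwining operators of type $\binom{P}{M\,N}$. Tensor products of morphisms are given by $(\phi\bt\psi)\cY(m,z)n=\cY(\phi m,z)\psi n$, so tensor products of surjections are surjective. The unit object is $V$, and the unit constraints are
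\begin{equation}\label{eq:unit}
\cY(a,z)m\mapsto Y(a,z)m,\qquad \cY(m,z)a\mapsto \pm e^{zL_{-1}}Y(a,-z)m .
\end{equation}
If $V$ has integer weights, then $e^{2\pi iL_0}$ is a twist. We write $c_{M,N}$ for the braiding and suppress associativity and unit constraints.

The next inequality goes back to Nahm \cite{N}, and the proof follows Miyamoto \cite{Mi1}.

\begin{lem}\label{lem:nahm}
In the situation of Theorem \ref{thm:tensor}, $\cd(M\bt N)\leq\cd(M)\,\cd(N)$.
\end{lem}
\begin{proof}
For $\lambda$ in the graded dual of $\overline{M\bt N}$ put $\phi_\lambda(m,n)=\lambda(\cY(m,z)n)$. For $a\in V_+$ the Jacobi identity gives
\[
\phi_\lambda(a_{(-1)}m,n)=\sum_{i\geq0}\pm z^{-1-i}\phi_\lambda(m,a_{(i)}n),\qquad
\phi_\lambda(m,a_{(-1)}n)=\sum_{i\geq0}\pm z^{-1-i}\phi_\lambda(a_{(i)}m,n).
\]
The total weight on the right is smaller than on the left. Choose homogeneous bases $m_i$ and $n_j$ of complements of $C_1(M)$ and $C_1(N)$. By induction, $\phi_\lambda(m,n)$ is a $\CC[z^{\pm1}]$-linear combination of the $\phi_\lambda(m_i,n_j)$, with coefficients independent of $\lambda$. Applying this to $L_{-1}m_i$ shows that the vector $(\phi_\lambda(m_i,n_j))_{i,j}$ solves a fixed first order linear system of size $\cd(M)\cd(N)$. This vector determines $\lambda$, because the coefficients of $\cY$ span $M\bt N$.
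\end{proof}

\section{Pairings and duals}\label{sec:pairings}

In this section $V$ is simple and self-dual, and one of the two cases of Theorem \ref{thm:tensor} holds. Write $\cC=\cC(V)$ and $\cR=\cR(V)$.

A non-zero morphism $M\to V$ is surjective, so it induces a non-zero map $\overline M\to\overline V=\CC$. Therefore
\begin{equation}\label{eq:hom}
\dim\Hom(M,V)\leq\cd(M).
\end{equation}
The symmetries of intertwining operators \cite{HLZ} and $V\cong V'$ give isomorphisms
\begin{equation}\label{eq:adj}
\Hom(Y\bt X,V)\cong\Hom(Y,X'),
\end{equation}
natural in $X,Y\in\cC$. For $X\in\cR$ let $\ev_X:X'\bt X\to V$ correspond to $\Id_{X'}$. Let $Q\in\cC$. For $g:Q\to X'$ the pairing $\ev_X\circ(g\bt\Id)$ corresponds to $g$. For $g:Q\to X$ the pairing $\ev_X\circ(\Id\bt g)$ corresponds to the transpose $g'$. In both cases the pairing determines $g$, and we say that $\ev_X$ is non-degenerate.

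The following is an analogue of Cramer's rule. It holds for any pairing, degenerate or not.

\begin{prop}\label{prop:cramer}
Let $X,Y\in\cC$ and let $\epsilon:Y\bt X\to V$ be a morphism. There are $T\in\cC$, a surjection $p:T\to V$ and a morphism $\gamma:T\to X\bt Y$ such that
\begin{equation}\label{eq:cramer}
\epsilon\circ(\Id_Y\bt p\bt\Id_X)=(\epsilon\bt\epsilon)\circ(\Id_Y\bt\gamma\bt\Id_X).
\end{equation}
\end{prop}
\begin{proof}
We may assume $\epsilon\neq0$. Define $\epsilon_n:Y^{\bt n}\bt X^{\bt n}\to V$ by $\epsilon_0=\Id_V$ and $\epsilon_n=\epsilon\circ(\Id_Y\bt\epsilon_{n-1}\bt\Id_X)$. The braid group $B_n=\langle\sigma_1,\dots,\sigma_{n-1}\rangle$ acts on $X^{\bt n}$. For $b\in\CC[B_n]$ put $\langle b\rangle_n=\epsilon_n\circ(\Id\bt b)$. Naturality of the braiding with respect to $\epsilon$ gives
\begin{equation}\label{eq:slide}
\begin{split}
\epsilon_2\circ(\Id\bt c_{X,X})&=(\epsilon\bt\epsilon)\circ(\Id_Y\bt c_{X,Y}^{-1}\bt\Id_X)=\epsilon_2\circ(c_{Y,Y}\bt\Id),\\
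\epsilon_2\circ(\Id\bt c_{X,X}^{-1})&=(\epsilon\bt\epsilon)\circ(\Id_Y\bt c_{Y,X}\bt\Id_X).
\end{split}
\end{equation}
By the first line, every braid $u$ on $X^{\bt n}$ can be traded for a braid $u^t$ on $Y^{\bt n}$, so that $\langle ub\rangle_n=\langle b\rangle_n\circ(u^t\bt\Id)$. If $u\in B_{n-1}$, then $u^t$ does not involve the first factor $Y$. With $T=Y^{\bt(n-1)}\bt X^{\bt(n-1)}$ we obtain three facts.
\begin{enumerate}
\item The kernel of $\langle\,\cdot\,\rangle_n$ is a left ideal.
\item If $a\in\CC[B_{n-1}]$, then $\langle a\rangle_n=\epsilon\circ(\Id_Y\bt\langle a\rangle_{n-1}\bt\Id_X)$.
\item If $u,v\in B_{n-1}$, then $\langle u\sigma_{n-1}^{\pm1}v\rangle_n$ has the form of the right side of \eqref{eq:cramer}. Here $\gamma$ is $u^t\bt v$, followed by $\Id_Y\bt\epsilon_{n-2}\bt\Id_X$, followed by $c_{X,Y}^{-1}$ or $c_{Y,X}$.
\end{enumerate}

Let $r_i=\sigma_i\sigma_{i+1}\cdots\sigma_{n-1}$ for $1\leq i\leq n$, so $r_n=1$. Define $P_1=\CC$ and $P_n=\bigoplus_ir_iP_{n-1}\subset\CC[B_n]$. This space has a basis of $n!$ braids $b_s$, one lying over each permutation $s$. For $i\leq l\leq n-2$ we have $r_i\sigma_l=\sigma_{l+1}r_i$. Hence $r_i^{-1}r_j=\sigma_{j-1}\cdots\sigma_{n-2}\,r_i^{-1}$ for $i<j$. As in \cite{EP}, it follows that
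\begin{equation}\label{eq:cosets}
r_i^{-1}r_j\in B_{n-1}\sigma_{n-1}^{\pm1}B_{n-1}\qquad\text{for }i\neq j.
\end{equation}

By \eqref{eq:hom} and Lemma \ref{lem:nahm}, the image of $\langle\,\cdot\,\rangle_n$ has dimension at most $(\cd(X)\cd(Y))^n$. So there is a least $n$ for which $\langle\,\cdot\,\rangle_n$ is not injective on $P_n$, and $n\geq2$. Let $\sum_jr_ja_j$ be a non-zero element of the kernel, with $a_j\in P_{n-1}$, and choose $i$ with $a_i\neq0$. By the first fact,
\[
\langle a_i\rangle_n=-\sum_{j\neq i}\langle r_i^{-1}r_ja_j\rangle_n .
\]
By \eqref{eq:cosets} and the other two facts, this is \eqref{eq:cramer} with $p=\langle a_i\rangle_{n-1}$. Finally $p\neq0$ by minimality of $n$, so $p$ is surjective.
\end{proof}

\begin{thm}\label{thm:rigid}
Every $X\in\cR$ is rigid in $\cC$, with dual $X'$ and evaluation $\ev_X$.
\end{thm}
\begin{proof}
Apply Proposition \ref{prop:cramer} to $Y=X'$ and $\epsilon=\ev_X$. By non-degeneracy in each of the two arguments, \eqref{eq:cramer} gives
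\begin{equation}\label{eq:zigzag}
(\Id_X\bt\epsilon)\circ(\gamma\bt\Id_X)=p\bt\Id_X,\qquad(\epsilon\bt\Id_Y)\circ(\Id_Y\bt\gamma)=\Id_Y\bt p .
\end{equation}
The morphism $(\Id_X\bt\epsilon\bt\Id_Y)\circ(\gamma\bt\gamma)$ equals $p\bt\gamma$ by the first identity and $\gamma\bt p$ by the second. Evaluate both on $\cY(t_1,z)t_2$, where $p(t_1)=\one$ and $p(t_2)=0$. By \eqref{eq:unit} we get $\gamma(t_2)=0$. Thus $\gamma=\mathrm{coev}\circ p$ for a morphism $\mathrm{coev}:V\to X\bt Y$. Cancelling the surjections $p\bt\Id_X$ and $\Id_Y\bt p$ in \eqref{eq:zigzag} gives the two rigidity axioms.
\end{proof}

\begin{prop}\label{prop:kernel}
Let $M\in\cC$ and $S\in\cR$. The kernel of any morphism $\pi:M\to S$ lies in $\cC$.
\end{prop}
\begin{proof}
Apply Proposition \ref{prop:cramer} to $\epsilon=\ev_S\circ(\Id\bt\pi):S'\bt M\to V$, and put
\[
g=(\Id_M\bt\epsilon)\circ(\gamma\bt\Id_M):T\bt M\to M.
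\]
Since $\ev_S$ is non-degenerate, \eqref{eq:cramer} says that $\pi\circ g=\pi\circ(p\bt\Id_M)$. So the image of $p\bt\Id_M-g$ lies in $\ker\pi$. Conversely, let $m\in\ker\pi$ and choose $t$ with $p(t)=\one$. The map $g$ factors through $\Id_T\bt\pi$, so it kills $\cY(t,z)m$. The map $p\bt\Id_M$ sends $\cY(t,z)m$ to $m$. Hence $\ker\pi$ equals the image of $p\bt\Id_M-g$, which is a quotient of $T\bt M\in\cC$.
\end{proof}

\begin{prop}\label{prop:length}
Let $0=M_0\subsetneq M_1\subsetneq\dots\subsetneq M_\ell=M$, where $\ell\geq1$, all $M_i$ lie in $\cC$ and all $M/M_i$ lie in $\cR$. Then $\ell<3\,\cd(M)^2$.
\end{prop}
\begin{proof}
First we note that a tensor product of non-zero morphisms $g_i:A_i\to D_i$, with $A_i\in\cC$ and $D_i\in\cR$, is non-zero. Indeed, the pairings $\ev_{D_i}\circ(\Id\bt g_i)$ are non-zero and hence surjective. Nesting them gives a surjection onto $V$ that factors through $\Id\bt g_1\bt\cdots\bt g_\ell$.

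Put $P=M^{\bt\ell}$. For an ordering $\alpha=(\alpha_1,\dots,\alpha_\ell)$ of $1,\dots,\ell$ let
\[
I_\alpha=M_{\alpha_1}\bt\cdots\bt M_{\alpha_\ell},\qquad Q_\alpha=(M/M_{\alpha_1-1})\bt\cdots\bt(M/M_{\alpha_\ell-1}).
\]
The natural maps $\bigoplus_\alpha I_\alpha\to P\to\bigoplus_\beta Q_\beta$ are $B_\ell$-equivariant, where braids permute the summands through their underlying permutations. The component $I_\alpha\to Q_\beta$ vanishes for $\alpha\neq\beta$, since then $\alpha_i<\beta_i$ for some $i$. For $\alpha=\beta$ it is non-zero by the first paragraph. So the image of the composite is a non-zero direct sum $N=\bigoplus_\alpha N_\alpha$. It is a $B_\ell$-equivariant subquotient of $P$.

Fix a non-zero weight space of $N$. A braid with non-trivial permutation fixes no index $\alpha$, so it has trace zero on this space. Now suppose that $a=\sum_sa_sb_s\in P_\ell$ acts by zero on $\overline P$. Then so does $b_s^{-1}a$ for every $s$. By Lemma \ref{lem:nil}, $b_s^{-1}a$ is nilpotent on our weight space. Its trace there is $a_s$ times the dimension, so $a_s=0$.

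Thus $P_\ell$ embeds in $\End(\overline P)$. Lemma \ref{lem:nahm} gives $(\ell/3)^\ell<\ell!\leq\cd(M)^{2\ell}$.
\end{proof}

\section{The criterion}

Let $U\subset V$ be the subalgebra of even vectors of integer weight. By our standing assumption on $V$ there is a $\ZZ/2\ZZ$-grading $V=U\oplus V^1$, given by the weight modulo $\ZZ$ or by the parity. Huang's theorem applies to $U$, and the next lemma lets us use it for $V$-modules. Miyamoto proved a statement of this kind for $C_2$-cofinite algebras \cite{Mi2}.

\begin{lem}\label{lem:orbifold}
Let $V$ be simple and strongly finitely generated. A $V$-module lies in $\cC(V)$ if and only if it lies in $\cC(U)$.
\end{lem}
\begin{proof}
Write $C_1^U(M)$ for the $C_1$-subspace over $U$. It is contained in $C_1(M)$, which gives one direction. For the other, let $M\in\cC(V)$ and assume $V^1\neq0$. Let $E$ be a graded complement of $C_1(M)$ and let $B\subset V_+$ be a finite set of homogeneous strong generators. We first show that
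\begin{equation}\label{eq:span}
M=C_1^U(M)+E+\mathrm{span}\{c_{(-n)}w\mid c\in B\cap V^1,\ w\in E,\ n\geq1\}.
\end{equation}

We use the standard increasing filtration, compare \cite{Li}. For homogeneous $v^i\in V_+$, $m\in M$ and $n_i\geq1$, give $v^1_{(-n_1)}\cdots v^r_{(-n_r)}m$ the degree $\sum\wt v^i+\mathrm{Re}\,\wt m$. By the commutator formula and induction on $r$, a mode $v_{(j)}$ raises the degree by at most $\wt v$, and by at most $\wt v-1$ if $j\geq0$. Negative modes therefore supercommute modulo terms of lower degree. The iterate formula then shows that, modulo lower degree, it is enough to consider monomials with all $v^i\in B$ and $m\in E$.

If such a monomial contains a generator from $U$, we move it to the left and obtain an element of $C_1^U(M)$. If it contains two generators $a,b\in V^1$, we move both to the left. The iterate formula gives
\[
a_{(-n)}b_{(-l)}u\equiv\big(a_{(-n)}b_{(-l)}\one\big)_{(-1)}u
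\]
modulo lower degree, since all other terms involve a non-negative mode of $a$ or $b$. The right side lies in $C_1^U(M)$. Induction on the degree proves \eqref{eq:span}.

Now let $\lambda$ be a linear form on $M$ that is supported on one weight $\mu$ and kills $C_1^U(M)$. It suffices to show that $\lambda=0$ once $\mathrm{Re}\,\mu$ is large. As $V$ is simple, there are homogeneous $a,b\in V^1$ and $s\in\ZZ$ with $a_{(s)}b=\one$. Let $c\in B\cap V^1$ and let $w\in E$ be homogeneous. By locality there is $K$, independent of $\lambda$, such that
\[
G=\Big(z_1z_2z_3\prod_{i<j}(z_i-z_j)\Big)^K\lambda\big(Y(a,z_1)Y(b,z_2)Y(c,z_3)w\big)
\]
is a polynomial. It is homogeneous, and its degree is $\mu$ plus a constant. Substituting $z_1=z_2+t$ and using associativity gives
\begin{equation}\label{eq:G}
G=\big((z_2+t)z_2z_3t(z_2+t-z_3)(z_2-z_3)\big)^K\lambda\big(Y(Y(a,t)b,z_2)Y(c,z_3)w\big).
\end{equation}
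The coefficients of $Y(a,t)b$ lie in $U=\CC\one\oplus U_+$, and $\lambda$ kills $C_1^U(M)$. So the last factor contains no positive power of $z_2$. This means $(\partial_1+\partial_2)^{4K+1}G=0$. By locality the same argument applies to the other two pairs of fields, so $(\partial_i+\partial_j)^{4K+1}G=0$ for all $i\neq j$. The three operators $\partial_i+\partial_j$ span the same space as $\partial_1,\partial_2,\partial_3$. Hence $\deg G\leq12K$, and $G=0$ for large $\mathrm{Re}\,\mu$.

Then the last factor of \eqref{eq:G} vanishes. Its coefficient of $t^{-s-1}$ is $\lambda(Y(c,z_3)w)$. Since $B$ is finite and $E$ is finite-dimensional, \eqref{eq:span} shows that $\lambda=0$ for large $\mathrm{Re}\,\mu$.
\end{proof}

\begin{thm}\label{thm:criterion}
Let $V$ be simple, self-dual and strongly finitely generated. Suppose that $S'\in\cC(V)$ for every simple $S\in\cC(V)$. Then $\cC(V)$ is closed under submodules and contragredients, and its objects have finite length. It is a rigid braided tensor category with duals given by contragredients. If $V$ has integer weights, it is ribbon.
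\end{thm}
\begin{proof}
The invariant form of $V$ restricts to a non-degenerate form on $U$, so $U$ is self-dual. A proper ideal of $U$ lies in $U_+$. It is thus orthogonal to $\one$, and by invariance to all of $U$. So $U$ is simple, and Section \ref{sec:pairings} applies to $U$ by the first case of Theorem \ref{thm:tensor}. By Lemma \ref{lem:orbifold} and the hypothesis, every simple object of $\cC(V)$ lies in $\cR(U)$.

Let $M\in\cC(V)$. We construct $V$-submodules $M=K_0\supset K_1\supset\cdots$, all in $\cC(V)$. If $K_j\neq0$, choose a simple quotient of $K_j$ and let $K_{j+1}$ be the kernel. By Proposition \ref{prop:kernel} for $U$, we have $K_{j+1}\in\cC(U)$ and therefore $K_{j+1}\in\cC(V)$. The modules $K_i/K_j$ for $i\leq j$ lie in $\cR(U)$, because this category is closed under extensions. Proposition \ref{prop:length} for $U$, applied to $M/K_j$, gives
\[
j<3\big(\dim M/C_1^U(M)\big)^2\qquad(j\geq1).
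\]
So the construction stops, and $M$ has finite length with composition factors in $\cR(V)$. The same is then true of every submodule of $M$. Thus $\cC(V)=\cR(V)$, and this category is closed under submodules.

The second case of Theorem \ref{thm:tensor} now makes $\cC(V)$ a braided tensor category, and it is rigid by Theorem \ref{thm:rigid} for $V$. By naturality of \eqref{eq:adj}, the categorical dual of a morphism is its transpose. The operator $L_0$ on $M'$ is the transpose of $L_0$ on $M$. So for integer weights the twist $e^{2\pi iL_0}$ is a ribbon structure.
\end{proof}

\begin{rem}
The hypothesis is necessary. If a simple module $S$ has a dual $S^*$ in $\cC(V)$, then \eqref{eq:adj} turns the evaluation into a non-zero map $S^*\to S'$. It is surjective, so $S'\in\cC(V)$.
\end{rem}

\begin{cor}\label{cor:super}
Corollary \ref{introcor} of the introduction holds.
\end{cor}
\begin{proof}
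With its Sugawara vector, $\AL_k(\g)$ has integer weights and is strongly generated by $\g$. By the Poincar\'e--Birkhoff--Witt theorem, a module is $C_1$-cofinite if and only if it is finitely generated. In particular all simple modules are $C_1$-cofinite. The contragredient of $\AL_k(\g)$ is the simple module whose lowest weight space is the trivial representation, so $\AL_k(\g)$ is self-dual. Now apply Theorem \ref{thm:criterion}.
\end{proof}

\section{$W$-algebras and their Zhu algebras}

Let $\g$ be a simple Lie algebra with normalized invariant form $(\,\cdot\,|\,\cdot\,)$, let $(e,h,f)$ be an $\mathfrak{sl}_2$-triple and let $k\neq-h^\vee$. We allow $e=h=f=0$. Put $x=h/2$ and let $\g=\bigoplus_{j\in\frac12\ZZ}\g_j$ be the eigenspace decomposition under $\mathrm{ad}\,x$. The element $f$ is even if only integers $j$ occur.

\subsection{The BRST complex}

We recall the construction of \cite{KRW,KW}. The complex is the vertex superalgebra
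\[
C=V^k(\g)\otimes F^{\mathrm{ch}}\otimes F^{\mathrm{ne}},\qquad L=L^{\g}+\partial J^x+L^{\mathrm{ch}}+L^{\mathrm{ne}}.
\]
Here $J^u$ is the current of $u\in\g$, the charged ghosts $F^{\mathrm{ch}}$ are attached to $\g_{>0}\oplus\g_{>0}^*$, and the neutral fields $F^{\mathrm{ne}}$ to $\g_{1/2}$. The differential $d$ is the zero mode of a field of weight one, and $dL=0$. The cohomology is concentrated in degree zero and equals $W^k(\g,f)$.

This algebra is purely even. It is strongly generated by one field of weight $1+j$ for each element of a homogeneous basis of the centralizer $\g^f$ lying in $\g_{-j}$, and here $j\geq0$. So it satisfies our standing assumptions, and it has integer weights if $f$ is even. An automorphism of $\g$ that fixes $(e,h,f)$ acts on $C$, commutes with $d$ and fixes $L$. It therefore acts on $W^k(\g,f)$.

For $u\in\g_j$ we have
\begin{equation}\label{eq:weights}
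L_0J^u=(1-j)J^u,\qquad L_1J^u=-2k(x|u)\one .
\end{equation}

\subsection{Zhu algebras}

Let $A(V)$ be the Zhu algebra for untwisted modules \cite{Z,DLM}, and $[a]$ the class of $a$. Vectors of weight in $\frac12+\ZZ$ have class zero. The lowest weight space $N$ of a simple module $S$ is a simple $A(V)$-module, and it determines $S$. The map
\[
\iota=e^{L_1}e^{\pi iL_0}
\]
induces an anti-automorphism of $A(V)$. The lowest weight space of $S'$ is $N^*$, on which $[a]$ acts by the transpose of $\iota[a]$.

The definition of $A(V)$ and the proof that $\iota$ is an anti-automorphism are formal. They need no lower bound on the weights, only that $L_1$ is locally nilpotent. So they apply to $C$, with the usual signs.

Put
\[
\fa=\bigoplus_{j\in\ZZ}\g_j,\qquad\fn=\bigoplus_{j\in\ZZ_{>0}}\g_j .
\]
Then $\fa$ is a reductive subalgebra containing the triple, and $f$ is even in $\fa$. For $u\in\g_j\subset\fa$ the zero mode of $J^u$ is $ut^{-j}$. Hence the elements
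\begin{equation}\label{eq:ubar}
\bar u=[J^u]-k(x|u)\qquad(u\in\fa)
\end{equation}
of $A(C)$ satisfy the commutation relations of $\fa$. The ghosts of integer weight generate the Clifford algebra $\Cl$ of $\fn\oplus\fn^*$.

\begin{thm}\label{thm:zhu}\textup{\cite{DK,Ge}}
Via \eqref{eq:ubar}, $A(C)=U(\fa)\otimes\Cl$, and $d$ induces the BRST differential whose zeroth cohomology is the finite $W$-algebra $U(\fa,f)$. Sending the class of a cocycle in $C$ to its class in $A(C)$ gives an isomorphism of algebras
\[
A(W^k(\g,f))\cong H^0(U(\fa)\otimes\Cl)=U(\fa,f).
\]
\end{thm}

For even $f$ this is the theorem of De Sole and Kac \cite{DK}, see also \cite{Ar2}. The general case is due to Genra \cite{Ge}.

\subsection{Primitive ideals}

Let $G_\fa$ be the connected subgroup of the adjoint group of $\g$ with Lie algebra $\fa$. Let $Z\subset G_\fa$ be the centralizer of the triple. It acts on $W^k(\g,f)$ and on $U(\fa,f)$. For a two-sided ideal $I$ of $U(\fa)$, the ideal $I\otimes\Cl$ is a subcomplex. Let $I_\dagger$ be the image of $H^0(I\otimes\Cl)$ in $U(\fa,f)$.

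\begin{thm}\label{thm:losev}\textup{\cite{Lo1,Lo2}}
Every finite-dimensional simple $U(\fa,f)$-module is annihilated by $I_\dagger$ for some primitive ideal $I$ of $U(\fa)$ whose associated variety is the closure of the orbit of $f$. For such an ideal $I$, the simple modules annihilated by $I_\dagger$ form a single $Z$-orbit.
\end{thm}

For the description of Losev's ideal $I_\dagger$ by Hamiltonian reduction and BRST cohomology see \cite{Gi,Lo2,Ar2,AE}. These references treat semisimple Lie algebras. The center of $\fa$ only contributes the same polynomial tensor factor to $U(\fa)$ and $U(\fa,f)$, and it acts by a character on each simple module.

\section{Contragredient modules of $W$-algebras}

In this section we prove

\begin{thm}\label{thm:dual}
Let $S$ be a simple ordinary $W^k(\g,f)$-module. Then $S'\cong S^\varphi$ for an automorphism $\varphi$ of $\g$ that fixes $(e,h,f)$.
\end{thm}

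\begin{proof}
Choose a Cartan subalgebra $\fh$ of $\g$ containing $h$. It is also a Cartan subalgebra of $\fa$. Let $\nu$ be a Chevalley involution of $\g$ that acts by $-1$ on $\fh$. It maps $\g_j$ to $\g_{-j}$, so it preserves $\fa$.

We first correct $\nu$ so that it fixes the triple. Let $n\in G_\fa$ be a Weyl group element of the $\mathfrak{sl}_2$ spanned by the triple, so that $n(h)=-h$. Then $n\nu$ maps $(e,h,f)$ to a triple with the same neutral element $h$. By Malcev's theorem \cite[Section 3.4]{CM}, two such triples are conjugate under the connected centralizer of $h$. This group has Lie algebra $\g_0$ and so lies in $G_\fa$. Hence there is $g\in G_\fa$ such that
\[
\psi=g\circ\nu\quad\text{fixes }(e,h,f).
\]

Next we compute $\iota$ on $U(\fa)\subset A(C)$. For $u\in\g_j\subset\fa$, equation \eqref{eq:weights} gives
\[
\iota[J^u]=(-1)^{1-j}\big([J^u]-2k(x|u)\big).
\]
Since $(x|u)=0$ unless $j=0$, we obtain $\iota(\bar u)=-(-1)^j\bar u$ for all $j$. In other words, $\iota$ restricts to the antipode of $U(\fa)$ composed with the action of $\exp(\pi i\,\mathrm{ad}\,x)\in G_\fa$. The automorphism $\psi$ fixes $x$ and preserves the form, so it sends $\bar u$ to $\overline{\psi(u)}$.

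Put $\kappa=\iota\circ\psi$, an anti-automorphism of $A(C)$. On $U(\fa)$ it is the composite of an element of $G_\fa$ with the anti-automorphism $\tau$ given by $\tau(u)=-\nu(u)$ for $u\in\fa$. We claim that
\begin{equation}\label{eq:fix}
\kappa(I)=I\qquad\text{for every primitive ideal }I\subset U(\fa).
\end{equation}
The connected group $G_\fa$ preserves all two-sided ideals, so it suffices to consider $\tau$. By Duflo's theorem \cite{D}, $I$ is the annihilator of a simple highest weight module. Let $U(\fa)$ act on the graded dual of this module through $\tau$. The result is a simple module with annihilator $\tau^{-1}(I)$. It has the same weights as the original module, because $\tau$ is the identity on $\fh$. So the two modules are isomorphic, which proves \eqref{eq:fix}.

Since $dL=0$, the operators $L_0$ and $L_1$ commute with $d$. They also preserve the cohomological degree. The same is therefore true of $\kappa$. The ideal $I\otimes\Cl$ of $A(C)$ is generated by $I$, so it is $\kappa$-stable by \eqref{eq:fix}. The isomorphism of Theorem \ref{thm:zhu} commutes with $\iota$, with $\psi$ and with $Z$, since on both sides these are induced by the same maps on cocycles. Thus, inside $A(W^k(\g,f))$,
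\begin{equation}\label{eq:fixdagger}
\kappa(I_\dagger)=I_\dagger .
\end{equation}

Now let $N$ be the lowest weight space of $S$. It is a finite-dimensional simple $U(\fa,f)$-module. Choose $I$ as in Theorem \ref{thm:losev} with $I_\dagger N=0$. The lowest weight space of $(S')^\psi$ is $N^*$, on which $[a]$ acts by the transpose of $\kappa[a]$. This module is simple, and $I_\dagger$ annihilates it by \eqref{eq:fixdagger}. By Theorem \ref{thm:losev} it is isomorphic to the twist of $N$ by some $z\in Z$. That twist is the lowest weight space of $S^z$. Simple modules are determined by their lowest weight spaces, so $(S')^\psi\cong S^z$. The theorem follows with $\varphi=z\psi^{-1}$.
\end{proof}

\begin{cor}\label{cor:dual}
A simple ordinary $W^k(\g,f)$-module $S$ is $C_1$-cofinite if and only if $S'$ is, and $\cd(S)=\cd(S')$. Moreover $W_k(\g,f)$ is self-dual.
\end{cor}
\begin{proof}
The automorphism $\varphi$ preserves conformal weights, so $C_1(S^\varphi)=C_1(S)$. For the second claim, which is well known, take $S=W_k(\g,f)$. The unique maximal ideal of $W^k(\g,f)$ is $\varphi$-stable, so $\varphi$ induces an isomorphism $S\cong S^\varphi$.
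\end{proof}

\section{Rigid tensor categories for $W$-algebras}

\begin{thm}\label{thm:W}
Let $\g$ be a simple Lie algebra, $f$ a nilpotent element and $k\neq-h^\vee$. Then $\cC(W_k(\g,f))$ is closed under submodules and contragredients, and its objects have finite length. It is a rigid braided tensor category with duals given by contragredients, and it is ribbon if $f$ is even.
\end{thm}
\begin{proof}
The algebra $W_k(\g,f)$ is simple, purely even and strongly finitely generated. It is self-dual by Corollary \ref{cor:dual}. A $W_k(\g,f)$-module has the same $C_1$-subspace over $W_k(\g,f)$ as over $W^k(\g,f)$. So by the same corollary, the contragredient of every simple $C_1$-cofinite module is $C_1$-cofinite. All hypotheses of Theorem \ref{thm:criterion} hold. For even $f$ the weights are integers.
\end{proof}

The proof of Theorem \ref{thm:criterion} also gives an explicit bound. If $f$ is even, then every non-zero $M\in\cC(W_k(\g,f))$ has length less than $3\,\cd(M)^2$.

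Finally we show that the simple quotient cannot be replaced by any other.

\begin{prop}\label{prop:sharp}
Let $V$ be a non-zero quotient of $W^k(\g,f)$ that is not simple. Then the $C_1$-cofinite $V$-module $W_k(\g,f)$ has no dual in any vertex tensor category of $V$-modules.
\end{prop}
\begin{proof}
Let $I\neq0$ be the unique maximal ideal of $V$, and put $N=V/I=W_k(\g,f)$. Suppose that $N$ has a dual with evaluation $\epsilon:N^*\bt N\to V$. If the image of $\epsilon$ lay in $I$, then $\Id_N\bt\epsilon$ would vanish by \eqref{eq:unit}, contradicting the rigidity axiom. So $\epsilon$ is surjective.

Let $\mathcal E=\epsilon\circ\cY$ be the corresponding intertwining operator. For $a\in I$, $m\in N^*$ and $n\in N$, locality gives $K\geq0$ with
\[
(t-z)^KY(a,t)\mathcal E(m,z)n=(t-z)^K\mathcal E(m,z)Y(a,t)n=0 .
\]
The powers of $z$ in $\mathcal E(m,z)n$ are bounded below, so the factor $(t-z)^K$ can be cancelled. Thus $Y(a,t)$ annihilates the image of $\epsilon$, which contains $\one$. Hence $a=0$, contradicting $I\neq0$.
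\end{proof}

\end{document}
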